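\documentclass{amsart}

\usepackage{amsthm, amsfonts, amssymb, amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\calO}{{\mathcal O}}
\newcommand{\calI}{{\mathcal I}}
\newcommand{\calQ}{{\mathcal Q}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bfm}{{\mathbf m}}
\newcommand{\NE}{\overline{NE}}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title[Surfaces on which every curve is ample]{Surfaces of arbitrary Picard number on which every curve is ample}
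\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct simply connected smooth complex projective surfaces of every Picard number on which all curves are ample. Their Mori cones and nef cones are therefore round, and every rational quadratic space of signature $(1,\rho-1)$ is the N\'eron--Severi space of such a surface. The surfaces are iterated double covers, and their curves are controlled by specializing them to a very general blow-up of the plane.
\end{abstract}

\maketitle

\section*{Introduction}

Let $S$ be a smooth complex projective surface, with Picard number $\rho$. We write $\NS(S)_\bbQ$ and $\NS(S)_\bbR$ for the spaces of rational and real divisors modulo numerical equivalence. By the Hodge index theorem the intersection form on them has signature $(1,\rho-1)$. A \emph{curve} on $S$ is reduced and irreducible, and it is \emph{negative} if its self-intersection is. A class is \emph{strictly nef} if it has positive degree on every curve.

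Given an ample class $H$, the \emph{positive cone} of $S$ is
$$\calQ(S)=\{D\in \NS(S)_\bbR \mid D^2\ge 0,\ H\cdot D\ge 0\}.$$
It is a self-dual cone over a ball of dimension $\rho-1$, and it lies between the nef cone and the Mori cone:
$$\Nef(S)\subseteq \calQ(S)\subseteq \NE(S).$$
The three cones coincide exactly when $S$ has no negative curve, and then we say that the Mori cone is \emph{round}. A stronger condition is that $C^2>0$ for every curve $C$. By the index theorem and Nakai's criterion, this says that every curve on $S$ is ample.

We consider the realization problem for round cones: which rational quadric cones are Mori cones of surfaces, and does either of the two conditions above bound the Picard number of a simply connected surface?

The classical round examples are the abelian surfaces, for which $\rho\le 4$ (see \cite[\S1.5]{Laz}). Kov\'acs \cite{Kov} proved that K3 surfaces with round Mori cone exist precisely for $\rho\le 11$. The product of any curve with an elliptic curve has no negative curves, because curves other than fibres move by translation. Such products have unbounded Picard number, but they are irregular and fibred. On blow-ups of the plane only parts of the Mori cone can be round (see \cite{dF}).

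The stronger condition meets an arithmetic difficulty as soon as $\rho\ge5$. By Meyer's theorem \cite[Ch.~IV]{Ser} the boundary of $\calQ(S)$ then contains a dense set of rational rays, and all of them must be strictly nef and non-effective, like the ray in Mumford's example \cite[Example 1.5.2]{Laz}. On a K3 surface such rays give elliptic fibrations instead. We are not aware of any earlier surface with $\rho\ge5$ on which all curves are ample, nor of regular surfaces with round Mori cone and unbounded Picard number. For surfaces of general type, even a lower bound on the self-intersections of curves is usually unknown; this is the bounded negativity conjecture (see \cite{BNC}).

Our results show that the index theorem is the only restriction.

\begin{theorem}\label{thm:rho}
For every $\rho\ge1$ there is a simply connected smooth complex projective surface $S$, with ample canonical class and Picard number $\rho$, on which every curve is ample. In particular
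$$\Nef(S)=\calQ(S)=\NE(S),$$
and every nonzero class on the boundary of this cone is strictly nef and is not the class of an effective $\bbR$-divisor.
\end{theorem}

\begin{theorem}\label{thm:forms}
Let $\Lambda$ be a quadratic space over $\bbQ$ of signature $(1,\rho-1)$. The surface in Theorem \ref{thm:rho} can be chosen with $\NS(S)_\bbQ$ isometric to $\Lambda$.
\end{theorem}

Both are consequences of the following construction, which also provides examples with other fundamental groups.

\begin{theorem}\label{thm:covers}
Let $Y$ be a smooth complex projective surface of Picard number one, with a finite morphism $Y\to\bbP^2$ of degree $e$. Let $s\ge1$, and let $N_1,\dots,N_s$ be integers with $N_j\ge 144\cdot 4^s$. There are a smooth projective surface $S$ and a Galois cover $S\to Y$ with group $(\bbZ/2)^s$ such that:
\begin{enumerate}
\item $\pi_1(S)\to\pi_1(Y)$ is an isomorphism and $K_S$ is ample;
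\item $\NS(S)_\bbQ$ has an orthogonal basis $H,\eta_1,\dots,\eta_s$ with $H^2=2^se$ and $\eta_j^2=-2^seN_j$;
\item every curve on $S$ is ample.
\end{enumerate}
\end{theorem}

The idea is as follows. Blow up $s$ large sets of very general points of the plane, and let $E_j$ be the sum of the exceptional curves over the $j$-th set. In the span of the line class $H$ and the $E_j$, the nef cone is the part of the positive cone lying in one orthant, the other orthants being cut off by the exceptional curves. We embed the blow-up in a fibre product of $\bbP^1$-bundles and smooth a multiple structure on it. The classes $H$ and $E_j$ survive on the smoothing $S$, but the exceptional curves do not. Moreover $S$ has involutions which change the signs of the $E_j$ independently, so that one orthant determines the whole cone.

Sections \ref{sec:polygons} and \ref{sec:nagata} prove the inequality for plane curves that we need. The method of Section \ref{sec:polygons} is not ours. It comes from OpenAI's work on Nagata's conjecture and on multipoint Seshadri constants \cite{OAI1,OAI2}, in the form given by Laface and Ugaglia \cite{LU}, combined with the cutting of diagrams of Dumnicki \cite{Dum} (see also \cite{Ito}). We give proofs because we need unequal multiplicities, uniformly as some of them tend to zero. Section \ref{sec:bundles} constructs the surfaces, using the relation between rank two bundles and double planes that goes back to Schwarzenberger \cite{Sch}, and Section \ref{sec:curves} studies their curves. Degeneration was used to find a strictly nef, non-ample class on a surface of Picard number two in $\bbP^1\times\bbP^2$ by Ottem \cite{Ott}.

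\section{Interpolation on polygons}
\label{sec:polygons}

For a finite set $A\subset\bbZ^2$, let $M(A)$ be the space spanned by the Laurent monomials $x^uy^v$ with $(u,v)\in A$. Let $\bfm=(m_1,\dots,m_n)$ be a sequence of positive real numbers; we write $(m^n)$ for a constant sequence.

We say that a compact convex polygon $\Delta\subset\bbR^2$ is \emph{annihilated} by $\bfm$ if the following holds. For every real $k>0$ and every set $A\subset\bbZ^2$ contained in a real translate of $k\Delta$, there are distinct points $p_1,\dots,p_n\in(\bbC^*)^2$ such that no nonzero $f\in M(A)$ has $\mult_{p_i}f>km_i$ for all $i$.

The condition on the points says that the evaluation map from $M(A)$ to the jets of order $\lfloor km_i\rfloor$ at the $p_i$ is injective. This is open in the points. Hence for spaces of polynomials we may look for the points anywhere in $\bbC^2$. Injectivity is also unaffected by holomorphic changes of coordinates, and it persists when the elements of a basis are replaced by functions uniformly close to them near the points.

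Being annihilated by $\bfm$ is invariant under translations and under $GL_2(\bbZ)$, which acts by automorphisms of the torus. We put
$$\Delta(a,b)=\conv\{(0,0),(a,0),(0,b)\}.$$
The \emph{vertical compression} of a polygon is obtained by sliding each vertical chord along its line until its lower end is on the horizontal axis. The \emph{horizontal compression} is defined symmetrically.

\begin{lemma}\label{lem:moves}
\begin{itemize}
\item[(a)] The triangle $\Delta(nm,m)$ is annihilated by $(m^n)$.
\item[(b)] If a line cuts $\Delta$ into polygons $\Delta'$ and $\Delta''$ annihilated by $\bfm'$ and $\bfm''$, then $\Delta$ is annihilated by $(\bfm',\bfm'')$.
\item[(c)] If the vertical or the horizontal compression of $\Delta$ is annihilated by $\bfm$, then so is $\Delta$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) If $A\subset(\alpha,\beta)+k\Delta(a,b)$, then $A-(\lceil\alpha\rceil,\lceil\beta\rceil)\subset k\Delta(a,b)$. So we may assume $A\subset k\Delta(nm,m)$. An element of $M(A)$ is then $f=\sum_{j\le km} f_j(x)y^j$ with $\deg f_j\le n(km-j)$. If $f$ has multiplicity greater than $km$ at $n$ distinct points of the line $y=0$, each $f_j$ vanishes to order greater than $km-j$ at these points. Hence $f=0$.

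(b) Write $A=A'\sqcup A''$, where $A'$ consists of the points in the closed piece corresponding to $\Delta'$. There are a nonzero linear form $\ell(u,v)=\ell_1u+\ell_2v$ and $\gamma\in\bbR$ with $\ell<\gamma$ on $A'$ and $\ell>\gamma$ on $A''$. Choose points $p_i'$ for $A'$ and $p_i''$ for $A''$. For real $\tau>0$ set $\phi_\tau(x,y)=(\tau^{\ell_1}x,\tau^{\ell_2}y)$.

Evaluating $f$ at the points $\phi_\tau(p_i')$ and $\phi_\tau^{-1}(p_i'')$ amounts to taking the jets of $\tau^{-\gamma}f\circ\phi_\tau$ at the $p_i'$ and of $\tau^{\gamma}f\circ\phi_\tau^{-1}$ at the $p_i''$. Use the basis $\tau^{|\ell(u,v)-\gamma|}x^uy^v$ of $M(A)$. As $\tau\to0$, the matrix of this map tends to the block diagonal matrix formed by the evaluation maps of $M(A')$ and $M(A'')$. So for small $\tau$ the map is injective, and the points are distinct.

(c) By symmetry it suffices to treat the vertical compression. Enlarging $A$ inside the given translate of $k\Delta$, we may assume that its column over $u$ consists of consecutive points $(u,v_u),\dots,(u,v_u+n_u)$. Then the functions $x^uy^{v_u}(y-1)^j$, with $0\le j\le n_u$, form a basis of $M(A)$. Substitute $y=1+\tau z$ and divide by $\tau^j$. As $\tau\to0$ these functions tend, locally uniformly, to the monomials $x^uz^j$, whose exponents lie in a translate of $k$ times the compression of $\Delta$. The assertion follows.
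\end{proof}

For $h,B>0$ and $\sigma\in\bbR$, consider the triangle
$$T_h(\sigma,B)=\conv\{(0,h),(\sigma-B,0),(\sigma,0)\}.$$
The point of the next lemma is that $\sigma$ is an arbitrary real number.

\begin{lemma}\label{lem:shear}
Let $a,b>0$, $h=\min\{a/3,b/2\}$ and $B=ab/h$. If $T_h(\sigma,B)$ is annihilated by $\bfm$ for some $\sigma\in\bbR$, then so is $\Delta(a,b)$.
\end{lemma}

\begin{proof}
Integral shears and translations change $\sigma$ by arbitrary integer multiples of $h$, so we may assume $0<\sigma\le h$. Put $\alpha=\sigma$ and $\beta=B-\sigma$. Since $B\ge 6h$, we have $\beta>0$. Let
$$Q=\conv\{(0,0),(\alpha,0),(h,h),(0,\beta)\}.$$
As $\alpha\le h$, this is a quadrilateral with a diagonal from $(0,0)$ to $(h,h)$. The map $(u,v)\mapsto(u-v,v)$ makes this diagonal vertical, and the vertical compression of the image of $Q$ is $T_h(\sigma,B)$. By Lemma \ref{lem:moves}(c), $Q$ is annihilated by $\bfm$.

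As in the previous proof, it is enough to consider sets $A\subset k\Delta(a,b)$. Let $g=y^2-x^2(1+x)$. In the local coordinates $z=y-x\sqrt{1+x}$ and $w=y+x\sqrt{1+x}$ at the origin we have $g=zw$. Order the monomials $z^iw^j$ by the weight $i/\alpha+j/\beta$, breaking ties by $j$. For a nonzero polynomial $f$, let $\nu(f)\in\bbZ_{\ge0}^2$ be the exponent of the least monomial in its expansion. The following estimate is \cite[Proposition 1.8]{LU}.

\begin{claim}
For every nonzero $f\in M(A)$ one has $\nu(f)\in kQ$.
\end{claim}

\begin{proof}
Give $x$ and $y$ the degrees $1/a$ and $1/b$. Then $f$ has degree at most $k$ and $g$ has degree $1/h$. Write $f=g^lf_0$ with $g\nmid f_0$, so that $f_0$ has degree at most $k'=k-l/h\ge0$.

The cubic $g=0$ is parametrized by $(t^2-1,\,t(t^2-1))$, and $f_0$ pulls back to a nonzero polynomial in $t$ of degree at most
$$k'\max\{2a,3b\}=k'B=k'(\alpha+\beta).$$
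The values $t=\pm1$ correspond to the two branches at the node, which are the coordinate axes of $(z,w)$. If $i$ and $j$ are the orders of $f_0$ along these axes, then $z^i$ and $w^j$ occur in $f_0$, and $i+j\le k'(\alpha+\beta)$. One of these two monomials therefore has weight at most $k'$, and so $\nu(f_0)\in k'\Delta(\alpha,\beta)$. Consequently
$$\nu(f)=\frac lh\,(h,h)+\nu(f_0)\in \frac lh\,Q+k'Q=kQ. \qedhere$$
\end{proof}

By Gaussian elimination, $M(A)$ has a basis $f_1,\dots,f_r$ with the $\nu(f_i)$ distinct. Give $z$ the weight $\omega_1=1/\alpha$ and $w$ a weight $\omega_2$ slightly larger than $1/\beta$. Then $\nu(f_i)$ is the only exponent of least weight in $f_i$, for each $i$. Hence suitable scalar multiples of the functions $f_i(\tau^{\omega_1}z,\tau^{\omega_2}w)$ converge, as $\tau\to0$ and locally uniformly on $\bbC^2$, to distinct monomials with exponents in $kQ$. Since $Q$ is annihilated by $\bfm$, the evaluation map of $M(A)$ is injective at suitable distinct points near the origin.
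\end{proof}

\begin{lemma}\label{lem:peel}
Let $a,b>0$ and $h=\min\{a/3,b/2\}$. Let $n\ge1$ be an integer and $0<m\le h$.
\begin{itemize}
\item[(a)] If $nm^2=ab$, then $\Delta(a,b)$ is annihilated by $(m^n)$.
\item[(b)] If $nm^2<ab$ and $\Delta\bigl((ab-nm^2)/h,\,h\bigr)$ is annihilated by $\bfm$, then $\Delta(a,b)$ is annihilated by $(m^n,\bfm)$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $B=ab/h$, $B'=nm^2/h$ and $\sigma=nm$, so that $B'\le\sigma$. The triangle $T_h(\sigma,B')$ projects onto $[0,\sigma]$, and its longest vertical chord, through $(\sigma-B',0)$, has length $hB'/\sigma=m$. A vertical compression followed by a horizontal one turns it into $\Delta(nm,m)$. By Lemma \ref{lem:moves} it is annihilated by $(m^n)$.

In case (a) we have $B'=B$, and Lemma \ref{lem:shear} applies. In case (b), a line through the vertex $(0,h)$ cuts $T_h(\sigma,B)$ into $T_h(\sigma,B')$ and $T_h(\sigma-B',B-B')$. The horizontal compression of the second triangle is $\Delta(B-B',h)$. We conclude by Lemmas \ref{lem:moves} and \ref{lem:shear}.
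\end{proof}

\section{A Nagata inequality for several sets of points}
\label{sec:nagata}

Points of $\bbP^2$ are \emph{very general} if every linear system of plane curves with assigned multiplicities at them has the least possible dimension. Given disjoint finite sets $Z_j\subset\bbP^2$, we denote by $H$ the class of a line on the blow-up of their union, and by $E_j$ the sum of the exceptional curves over $Z_j$.

\begin{proposition}\label{pro:nef}
Let $Z_1\sqcup\dots\sqcup Z_t$ be a set of very general points, with $|Z_j|=n_j\ge1$. Let $m_1,\dots,m_t$ be real numbers with
$$0\le m_j\le \frac1{3\cdot2^{t-1}},\qquad \sum_{j=1}^t n_jm_j^2=1.$$
Then $D=H-\sum m_jE_j$ is nef.
\end{proposition}

\begin{proof}
We may omit the sets with $m_j=0$, and number the others so that $n_1m_1^2\le\dots\le n_tm_t^2$. Put
$$v_j=\sum_{i\ge j}n_im_i^2,\qquad h_j=\frac1{3\cdot 2^{j-1}}.$$
For $1\le j<t$ we have $v_{j+1}\ge (t-j)/t\ge1/(j+1)$. Let $\Delta_1=\Delta(1,1)$ and $\Delta_{j+1}=\Delta(v_{j+1}/h_j,h_j)$. For the triangle $\Delta_j$, the numbers $ab$ and $h$ of Lemma \ref{lem:peel} are $v_j$ and $h_j$. Indeed, this is clear for $j=1$, and
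$$\frac{v_{j+1}}{3h_j}\ge\frac{2^{j-1}}{j+1}\ge\frac12>\frac{h_j}2=h_{j+1}.$$
Since $m_j\le h_j$, Lemma \ref{lem:peel} and descending induction show that $\Delta_j$ is annihilated by $(m_j^{n_j},\dots,m_t^{n_t})$. Taking $j=1$, we find that no nonzero form of degree $k>0$ has multiplicity greater than $km_j$ at all points of $Z_j$, for all $j$. As bigness is an open condition, $D$ is not big.

Suppose that $D\cdot C<0$ for a curve $C$. Since $D^2=0$, for small $\epsilon>0$ the class $D-\epsilon C$ has positive square and positive degree, so it is big. Then $D$ is big as well, a contradiction.
\end{proof}

To exclude curves of self-intersection zero we need a strict inequality. We obtain it by letting sixteen points collide and applying Nagata's theorem, as in \cite[\S2]{CMR}.

\begin{lemma}\label{lem:collision}
Let $m\ge1$ and $\mu_1,\dots,\mu_n\ge0$ be integers. Suppose that there is a nonzero form of degree $k$ with multiplicities at least $(m^{16},\mu_1,\dots,\mu_n)$ at $n+16$ very general points. Then there is one with multiplicities at least $(4m+1,\mu_1,\dots,\mu_n)$ at $n+1$ very general points.
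\end{lemma}

\begin{proof}
Let $p_0,\dots,p_n$ be very general, and choose affine coordinates with $p_0$ at the origin. Let $r_1,\dots,r_{16}\in\bbC^2$ be very general. By semicontinuity there is a nonzero polynomial $F_\tau(x,y)$ of degree at most $k$, with coefficients in $\bbC[\tau]$, having multiplicity at least $m$ at the points $\tau r_i$ and at least $\mu_i$ at $p_i$ for $i\ge1$. After dividing by a power of $\tau$ we have $F_0\ne0$.

Write $F_\tau(\tau x,\tau y)=\tau^lG_\tau(x,y)$ with $G_0\ne0$. Then
$$\deg G_0\le l\le\mult_{p_0}F_0,$$
and $G_0$ has multiplicity at least $m$ at each $r_i$. Nagata \cite{Nag} proved that a nonzero polynomial with multiplicity at least $m\ge1$ at sixteen very general points has degree greater than $4m$. Hence $F_0$ has the required multiplicities.
\end{proof}

\begin{proposition}\label{pro:nagata}
Let $Z_1\sqcup\dots\sqcup Z_s$ be a set of very general points, with $|Z_j|=N_j\ge144\cdot4^s$. Let $\Gamma$ be an effective divisor of degree $d>0$ on $\bbP^2$, and put $M_j=\sum_{p\in Z_j}\mult_p\Gamma$. Then
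$$d^2>\sum_{j=1}^s\frac{M_j^2}{N_j}.$$
\end{proposition}

\begin{proof}
Let $R$ be the square root of the right hand side; we may assume $R>0$. The numbers $m_j=M_j/(N_jR)$ satisfy $\sum N_jm_j^2=1$, so $m_j\le N_j^{-1/2}\le1/(12\cdot2^s)$. By Proposition \ref{pro:nef} the class $D=H-\sum m_jE_j$ is nef. Intersecting it with the strict transform of $\Gamma$ gives $d\ge\sum m_jM_j=R$.

Assume that $d=R$. Because the points are very general, permuting them takes effective classes to effective classes. The average of the class of the strict transform of $\Gamma$, over all permutations preserving each $Z_j$, is $dH-\sum(M_j/N_j)E_j=dD$. So $kD$ is an integral effective class for some integer $k>0$.

Say $m_1>0$. Replace sixteen points of $Z_1$ by a single very general point, with exceptional curve $E_0$, and let $E_1'$ correspond to the rest of $Z_1$. The class
$$D'=H-4m_1E_0-m_1E_1'-\sum_{j\ge2}m_jE_j$$
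has square zero and multiplicities at most $1/(3\cdot2^s)$. It is nef by Proposition \ref{pro:nef} with $t=s+1$. By Lemma \ref{lem:collision} the class $kD'-E_0$ is effective. This is impossible, since $D'\cdot(kD'-E_0)=-4m_1<0$.
\end{proof}

\section{Double covers from rank two bundles}
\label{sec:bundles}

For a vector bundle $V$ on $\bbP^2$, we denote by $\bbP(V)$ the bundle of one-dimensional quotients of $V$ and by $L$ its tautological class. Thus $H^0(\bbP(V),kL)=H^0(\bbP^2,\Sym^kV)$ for $k\ge0$. On any variety mapping to $\bbP^2$, the pullback of a line will be denoted by $H$.

\begin{lemma}\label{lem:bundle}
Let $Z\subset\bbP^2$ be a set of $N\ge2$ general points, and let $c\ge3$ be the integer with $\binom{c-1}2<N\le\binom c2$. There is a rank two vector bundle $V$ with $\det V=\calO(c)$ such that:
\begin{itemize}
\item[(a)] $V(-1)$ is globally generated, and hence $L$ is very ample;
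\item[(b)] the divisor of some section $u$ of $L$ is the blow-up of $\bbP^2$ at $Z$, and $cH-L$ restricts on it to the sum of the exceptional curves.
\end{itemize}
\end{lemma}

\begin{proof}
We use the Serre construction \cite[Theorem 5.1.1]{HL}: there is an extension
$$0\to\calO\to V\to\calI_Z(c)\to0$$
with $V$ locally free, provided that every form of degree $c-3$ vanishing at all points of $Z$ but one vanishes on $Z$. This holds here, because $N-1\ge\binom{c-1}2=h^0(\calO(c-3))$, so such a form is zero.

Since $N\le\binom c2=h^0(\calO(c-2))$, we have $H^1(\calI_Z(c-2))=0$, and therefore $H^1(V(-2))=0$. The space $H^2(V(-3))$ is dual to $H^0(V^\vee)=H^0(V(-c))$, which vanishes by the exact sequence. So $V(-1)$ is $0$-regular in the sense of Castelnuovo and Mumford, and (a) follows.

Let $u$ be the section given by $\calO\to V$. Its divisor is $\bbP(\calI_Z(c))$. As $Z$ is reduced, this is the blow-up of $Z$, and its tautological class is $cH$ minus the exceptional divisor.
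\end{proof}

From now on $Y$, $e$ and $N_1,\dots,N_s$ are as in Theorem \ref{thm:covers}. Fix sets $Z_j$ as in Proposition \ref{pro:nagata}, and let $c_j,V_j,L_j,u_j$ be attached to $Z_j$ by Lemma \ref{lem:bundle}. Set
$$W=\bbP(V_1)\times_{\bbP^2}\dots\times_{\bbP^2}\bbP(V_s),\qquad \eta_j=c_jH-L_j\in\Pic(W).$$
Since the $Z_j$ are disjoint, the subscheme
$$X=\{u_1=\dots=u_s=0\}\subset W$$
is the blow-up of $\bbP^2$ at their union, and $\eta_j|_X=E_j$.

Let $U=\bigoplus_jH^0(\bbP^2,\Sym^2V_j)$. For $q=(q_1,\dots,q_s)\in U$, let $D_j\subset\bbP(V_j)$ be the zero scheme of $q_j$, regarded as a section of $2L_j$. Put
$$W_q=D_1\times_{\bbP^2}\dots\times_{\bbP^2}D_s\subset W,\qquad S_q=Y\times_{\bbP^2}W_q.$$
For $q^0=(u_1^2,\dots,u_s^2)$ the scheme $W_{q^0}$ is supported on $X$. On the other hand, $\Sym^2V_j$ is globally generated of rank three, so a general $q_j$ vanishes at no point of $\bbP^2$. In that case $D_j\to\bbP^2$ is finite and flat of degree two.

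To compute the Picard group of $S_q$ we use the following form of the Noether--Lefschetz theorem.

\begin{theorem}[{Ravindra--Srinivas \cite[Theorem 1]{RS}}]\label{thm:RS}
Let $P$ be a normal complex projective threefold, and let $f\colon P\to\bbP^n$ be a morphism with $f^*\calO(1)$ ample. Assume that $(f_*\omega_P)(1)$ is globally generated. If $\Sigma$ is the preimage of a very general hyperplane, then the restriction map from the divisor class group of $P$ to that of $\Sigma$ is an isomorphism.
\end{theorem}

\begin{proposition}\label{pro:surface}
Choose $q_1,\dots,q_s$ successively, each very general with respect to the previous ones. Then $S=S_q$ is a smooth connected surface, finite over $\bbP^2$, which satisfies (1) and (2) of Theorem \ref{thm:covers}. It is a Galois cover of $Y$ with group $(\bbZ/2)^s$, generated by involutions $\iota_1,\dots,\iota_s$ such that
$$\iota_j^*H=H,\qquad\iota_j^*\eta_j=-\eta_j,\qquad\iota_j^*\eta_i=\eta_i\quad(i\ne j).$$
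\end{proposition}

\begin{proof}
Let $S_0=Y$ and $S_j=S_{j-1}\times_{\bbP^2}D_j$. Assume that $S_{j-1}$ is smooth and connected, and that its projection $\psi$ to $\bbP^2$ is finite. The threefold
$$P_j=S_{j-1}\times_{\bbP^2}\bbP(V_j)$$
is a $\bbP^1$-bundle over $S_{j-1}$, and its projection $g$ to $\bbP(V_j)$ is finite. Let $f$ be the composition of $g$ with the embedding given by $|2L_j|$. Then $f^*\calO(1)$ is ample, and $S_j$ is the preimage of a very general hyperplane.

By the theorems of Bertini and Lefschetz, $S_j$ is smooth and connected, and
$$\pi_1(S_j)\cong\pi_1(P_j)\cong\pi_1(S_{j-1}).$$
It is a double cover of $S_{j-1}$, hence finite over $\bbP^2$.

We have $K_{P_j}=K_{S_{j-1}}+c_jH-2L_j$, where pullbacks are understood. By flat base change, $g_*\omega_{P_j}\otimes\calO(2L_j)$ is the pullback to $\bbP(V_j)$ of $(\psi_*\omega_{S_{j-1}})(c_j)$. By Kodaira vanishing $(\psi_*\omega_{S_{j-1}})(3)$ is $0$-regular, hence globally generated. Since $c_j\ge3$, Theorem \ref{thm:RS} applies and gives
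$$\Pic(S_j)\cong\Pic(P_j)=\Pic(S_{j-1})\oplus\bbZ L_j.$$
As $\NS(Y)_\bbQ=\bbQ H$, it follows by induction that $H,\eta_1,\dots,\eta_s$ span $\NS(S)_\bbQ$.

The class of $W_q$ in $W$ is $\prod_j(2L_j)=2^s[X]$, and $S\to W_q$ has degree $e$. Therefore the intersection numbers of $H,\eta_1,\dots,\eta_s$ on $S$ are $2^se$ times those of $H,E_1,\dots,E_s$ on $X$. This proves (2).

By adjunction, $K_S$ is the pullback of $K_Y+(c_1+\dots+c_s)H$. The regularity statement above shows that $K_Y+3H$ is globally generated, and $c_1>3$, so $K_S$ is ample. This completes the proof of (1).

Finally, let $\iota_j$ be induced by the covering involution of $D_j\to\bbP^2$. It fixes $H$ and the $\eta_i$ with $i\ne j$, which come from the other factors. The class $\eta_j+\iota_j^*\eta_j$ is the pullback of the norm of $\eta_j|_{D_j}$, so it is a multiple of $H$. It is also orthogonal to $H$, hence zero.
\end{proof}

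\section{Curves on the covers}
\label{sec:curves}

Only one orthant of curve classes has to be controlled, and for this we specialize $q$ to $q^0$.

\begin{proposition}\label{pro:orthant}
There is a countable union $U'$ of proper closed subsets of $U$ with the following property. Let $q\notin U'$, and let $C\subset W_q$ be a curve such that $H\cdot C>0$ and $\eta_j\cdot C\ge0$ for all $j$. Then
\begin{equation}\label{eq:main}
(H\cdot C)^2>\sum_{j=1}^s\frac{(\eta_j\cdot C)^2}{N_j}.
\end{equation}
\end{proposition}

\begin{proof}
The Hilbert scheme of one-dimensional subschemes of $W$ has countably many connected components $T$, each of them projective. The pairs $(q,[C])\in U\times T$ with $C\subset W_q$ form a closed set, so their image $U_T$ in $U$ is closed. Let $U'$ be the union of those $U_T$ which are different from $U$.

Take $q\notin U'$ and $C\subset W_q$ as in the statement, and let $T$ be the component containing $[C]$. Then $U_T=U$, so $T$ contains a subscheme of $W_{q^0}$. Its fundamental $1$-cycle is an effective divisor $C_0$ on $X$, which has the same degree as $C$ with respect to every line bundle on $W$.

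Write $C_0$ as the strict transform of an effective divisor $\Gamma$ on $\bbP^2$, plus a non-negative combination of exceptional curves. The degree of $\Gamma$ is $H\cdot C>0$. Exceptional curves meet each $E_j$ non-positively, so with the notation of Proposition \ref{pro:nagata} we have
$$0\le\eta_j\cdot C=E_j\cdot C_0\le M_j.$$
That proposition now gives \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:covers}]
Choose $q$ as in Proposition \ref{pro:surface}. We can also arrange that $q\notin U'$. For this, require at the $j$-th step that the affine space of all elements of $U$ beginning with $q_1,\dots,q_j$ be contained in none of the closed sets forming $U'$; this holds for a very general $q_j$. Let $S=S_q$. It remains to prove (3).

Let $C$ be a curve on $S$, and put $d=H\cdot C$ and $n_j=\eta_j\cdot C$. We have $d>0$, because $S$ is finite over $\bbP^2$. Expanding the class of $C$ in the orthogonal basis of (2) gives
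$$C^2=\frac1{2^se}\Bigl(d^2-\sum_{j=1}^s\frac{n_j^2}{N_j}\Bigr).$$
Replacing $C$ by $\iota_j(C)$ changes the sign of $n_j$, and preserves $d$, $C^2$ and the other $n_i$. So in computing $C^2$ we may assume that all $n_j\ge0$. The pushforward of $C$ to $W$ is a positive multiple of a curve in $W_q$, and inequality \eqref{eq:main} is homogeneous. By Proposition \ref{pro:orthant} and the projection formula, $C^2>0$.

Thus the class of every curve lies in the interior of $\calQ(S)$. Two classes in the interior have positive intersection, so every curve is ample by Nakai's criterion.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:rho} and \ref{thm:forms}]
Put $s=\rho-1$. In a suitable basis the quadratic form of $\Lambda$ is
$$a_0x_0^2-a_1x_1^2-\dots-a_sx_s^2,$$
where the $a_j$ are positive integers. Let $Y\subset\bbP^3$ be a very general surface of degree $e=2^{s+4}a_0$. It is simply connected, has ample canonical class, and has Picard number one by the Noether--Lefschetz theorem. If $s=0$ we take $S=Y$.

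If $s\ge1$, project $Y$ to $\bbP^2$ from a point outside it, and apply Theorem \ref{thm:covers} with $N_j=144\cdot4^sa_0a_j$. The resulting surface $S$ is simply connected, $K_S$ is ample, and all curves on $S$ are ample. The numbers $2^se/a_0$ and $2^seN_j/a_j$ are squares, so $\NS(S)_\bbQ$ is isometric to $\Lambda$.

All curves lie in the interior of $\calQ(S)$, so $\NE(S)=\calQ(S)$, and by duality $\Nef(S)=\calQ(S)$. Every nonzero effective $\bbR$-divisor also lies in the interior, and a nonzero class on the boundary has positive intersection with every class in the interior. This proves the remaining assertions.
\end{proof}

\begin{remark}
On these surfaces any two curves meet, the complement of every curve is affine, and every non-constant morphism to a projective variety is finite. If $\rho\ge5$, Meyer's theorem shows that the rays of strictly nef line bundles with no effective multiple are dense in the boundary of the nef cone.
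\end{remark}

\begin{remark}
Some hypothesis on $Y$ is needed in Theorem \ref{thm:covers}, since a non-ample curve on $Y$ pulls back to a non-ample effective divisor on $S$. The constant $144\cdot4^s$ enters only through Proposition \ref{pro:nagata}, and we have not tried to optimize it. Both the points $Z_j$ and the equations $q_j$ are very general, so the argument does not provide examples defined over a number field.
\end{remark}

\end{document}
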